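\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{INFINITE TOPOLOGICAL ENTROPY FOR BILLIARD MAPS OF SMOOTH STRICTLY CONVEX TABLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct strictly convex planar domains with $C^\infty$ boundary whose billiard maps have infinite topological entropy. A Denjoy--Carleman class contains such a table exactly when it is not quasianalytic. Infinite entropy is generic among convex tables whose curvature has a zero of infinite order.

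The orbits are found by shadowing arbitrary sequences in a countable alphabet of chains of windows. As consequences we obtain ergodic invariant measures of infinite entropy, and we determine the smooth convex tables near which the entropy is bounded.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
This paper settles, in the negative, the question of whether the billiard map of a smooth strictly convex table must have finite topological entropy. Finiteness is classical when the curvature is positive, and it was proved for the stadium in \cite{BC,CT}. The study of the topological entropy of hyperbolic billiard maps goes back to Chernov \cite{Ch}.

\subsection{Main results}
A {\em table} is a compact convex set $\Omega\subset\R^2$ with non-empty interior and $C^\infty$ boundary. It is {\em strictly convex} if $\partial\Omega$ contains no segment. In that case the {\em billiard map} $T_\Omega$, which sends a boundary point and an angle to the next point and angle of reflection, is a homeomorphism of the compact annulus
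$$\mathbb A=\partial\Omega\times[0,\pi].$$
It fixes $\partial\mathbb A$ pointwise and is a $C^\infty$ diffeomorphism of the interior. So its topological entropy $\htop(T_\Omega)$ is defined in the usual way. Throughout the paper, time is the number of reflections.

A point of $\partial\Omega$ is {\em infinitely flat} if the curvature and all of its derivatives vanish there. We prove the following.

\begin{theorem}\label{main}
There is a strictly convex table $\Omega$ such that:
\begin{enumerate}
\item $\partial\Omega$ is real-analytic and positively curved except at two points.
\item $\htop(T_\Omega)=\infty$.
\item $T_\Omega$ has an ergodic invariant probability measure of infinite entropy.
\end{enumerate}
\end{theorem}

A table which contains the origin in its interior is described in polar coordinates $(\varrho,\varphi)$ by $\varrho\le 1/u(\varphi)$, where $u\in C^\infty(\R/2\pi\Z)$, $u>0$ and $u''+u\ge0$. Its curvature is $u''+u$ times a smooth positive function. Tables carry the $C^\infty$ topology of the functions $u$. Let $\mathcal F$ be the Baire space of tables which are infinitely flat at $\varphi=0$.

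\begin{theorem}\label{generic}
For a residual set of $\Omega\in\mathcal F$, the curvature vanishes at exactly one point and $\htop(T_\Omega)=\infty$.
\end{theorem}

An elementary converse shows that the infinitely flat point is necessary.

\begin{theorem}\label{finite}
If a table has no infinitely flat point, then $\htop(T_\Omega)$ is bounded on a neighborhood of it.
\end{theorem}

We also find the exact regularity at which infinite entropy becomes possible. A {\em weight} is a sequence $M=(M_k)_{k\ge0}$ such that $M_0=1$ and the ratios $\rho_k:=M_k/M_{k-1}$ satisfy $1\le\rho_1\le\rho_2\le\cdots$. A table is {\em of class $C\{M\}$} if its boundary is the regular zero set of a function $\Phi$, defined near $\partial\Omega$, whose derivatives of order $k$ are bounded by $C^{k+1}k!M_k$ for some $C$ and all $k$. The weight $M_k=1$ gives the analytic tables, and $M_k=(k!)^{s-1}$ gives the Gevrey class of order $s$.

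\begin{theorem}\label{carleman}
Let $M$ be a weight. There is a strictly convex table of class $C\{M\}$ with $\htop(T_\Omega)=\infty$ if and only if
\begin{equation}\label{nqa}
\sum_{k\ge1}\frac1{k\rho_k}<\infty,
\end{equation}
that is, if and only if $C\{M\}$ is not quasianalytic. In particular, such tables exist in every Gevrey class of order $s>1$.
\end{theorem}

\subsection{Applications}

\begin{theorem}\label{closure}
The following are equivalent for a table $\Omega$:
\begin{enumerate}
\item $\Omega$ has an infinitely flat point.
\item $\Omega$ is a limit of strictly convex tables of infinite entropy.
\item $\Omega$ is a limit of real-analytic tables of positive curvature whose entropies tend to infinity.
\end{enumerate}
\end{theorem}

Thus, even for analytic tables of positive curvature, bounds on $1/u$, on $u$ and on all the derivatives of $u$ do not bound the entropy.

\begin{theorem}\label{higher}
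For every $n\ge2$ there is a strictly convex body in $\R^n$ with $C^\infty$ boundary whose billiard map has infinite topological entropy.
\end{theorem}

\subsection{Comparison to other results in the literature}
When the curvature is positive, $T_\Omega$ is smooth up to $\partial\mathbb A$, and its entropy is finite by the general bound for Lipschitz maps \cite{Bo}. The entropy of the Liouville measure is finite for a much wider class of tables \cite{KS}. Polygons have zero entropy \cite{K87}. For the stadium, B\"acker and Chernov \cite{BC} proved the upper bound $\log 6$, and \v Cin\v c and Troubetzkoy \cite{CT} improved it to $\log 3.49066$. Lower bounds for stadia and related tables are in \cite{MZ}. Infinite entropy is known for the Lorentz gas with infinite horizon \cite{Ch}, where the map is discontinuous and the free flights are unbounded. For smooth convex tables, recent work concerns positivity of the entropy for generic boundaries, see \cite{BDLGT,BFLS}.

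The closest result is due to Clarke and Ram\'irez-Ros \cite{CR}. For $C^1$ tables made of circular arcs, they code nearly grazing orbits with infinitely many symbols and obtain a {\em return map} of infinite entropy. As they point out, this is not a statement about the billiard map, since the return times are unbounded. To our knowledge, no smooth convex table whose billiard map has infinite entropy was known.

Mather \cite{Ma82} showed that a zero of the curvature lets orbits pass from small angles of reflection to large ones. We need orbits which do so in a controlled number of reflections, and which have many choices on the way.

Several of our tools come from earlier work. Building a table around an inscribed polygon whose vertices accumulate at a point is Halpern's idea \cite{Ha}. Continuing a trajectory through corners to a true orbit is a form of the anti-integrable limit of Aubry and Abramovici \cite{AA}, and we carry it out by constrained maximization in the spirit of \cite{Ma91}. Creating entropy by small oscillations about a degenerate curve is a device of Misiurewicz \cite{Mi} and Newhouse \cite{Ne}.

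\subsection{Overview of the construction}
Near an infinitely flat point, a smooth convex curve can resemble a polygon after rescaling, provided that the angles of the polygon decay quickly. The proof has three ingredients.
\begin{enumerate}
\item \underline{Windows} (\S\ref{sec-model}). We start from a polygon whose $n$-th angle is $e^{-n}$. Every second vertex is replaced by $N$ vertices on an ellipse whose foci are the two adjacent vertices. A trajectory from one focus to the other can be reflected near any of these $N$ points.
\item \underline{Shadowing} (\S\ref{sec-shadow}, \S\ref{sec-ladder}). An orbit descends the polygon to a great depth, jumps over the flat point, and climbs the other side. It crosses the rest of the table in a number of reflections which does not depend on the depth. So a fixed proportion of its reflections offer $N$ choices.
\item \underline{Regularity} (\S\ref{sec-reg}). The polygons for all $N$ are placed along one curve, at increasing depths, within a given non-quasianalytic class.
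\end{enumerate}
Nothing is assumed about the rest of the table. We cross it by letting the number of reflections there vary, and charging a fixed price for each.

\subsection{Notation}
\begin{enumerate}
\item $L$ is the perimeter of the table and $\kappa$ is its curvature. Arcs of $\partial\Omega$ are closed.
\item $|AB|$ is the Euclidean distance, and $G(A,B,C):=|AB|+|BC|-|AC|$.
\item $\mathcal S$ is the set of non-increasing functions $[-2,3]\to[0,\infty)$, and $\|\cdot\|$ is the norm of $L^1[-2,3]$.
\item $a\lesssim b$ means $a\le Cb$ for a constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$.
\end{enumerate}

\section{The grazing limit -- windows for step functions}\label{sec-model}
In this section we study a model of nearly horizontal trajectories over a nearly horizontal convex curve. A function $\sigma\in\mathcal S$ stands for the inclination of the curve. The passage to true billiards is made in \S\ref{sec-ladder}.

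\subsection{Trapping intervals}
For $\sigma\in\mathcal S$ and $-2\le a<b<c\le3$ put
$$m(a,b):=\frac1{b-a}\int_a^b\sigma,\qquad D(a,b,c):=2\sigma(b)-m(a,b)-m(b,c),$$
$$g(a,b,c):=\frac{(b-a)(c-b)}{c-a}\bigl(m(a,b)-m(b,c)\bigr)^2.$$
We also allow $c=\infty$ in $D$, with $m(b,\infty):=0$. Here $m$ is the inclination of a chord, $D=0$ is the law of reflection, and $g$ is the model for $2G$.

\begin{definition}
Let $J=[b^-,b^+]$, and let $H\subset[-2,b^-)$ and $H'\subset(b^+,3]\cup\{\infty\}$ be non-empty compact sets. We call $J$ {\em $\eta$-trapping} between $H$ and $H'$ if
$$D(a,b^-,c)\ge\eta\quad\text{and}\quad D(a,b^+,c)\le-\eta\qquad\text{for all }a\in H,\ c\in H'.$$
\end{definition}

\begin{lemma}\label{stable}
Suppose that $J$ is $2\eta$-trapping between $H$ and $H'$ for $\sigma$, where $\eta>0$, and that $\sigma$ is continuous at the endpoints of $J$. Then $J$ is $\eta$-trapping between $H$ and $H'$ for all $\tilde\sigma\in\mathcal S$ with $\|\tilde\sigma-\sigma\|$ small enough.
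\end{lemma}
\begin{proof}
The averages satisfy $|\tilde m(a,b)-m(a,b)|\le\|\tilde\sigma-\sigma\|/(b-a)$. By monotonicity, $\tilde m(b,b+\varepsilon)\le\tilde\sigma(b)\le\tilde m(b-\varepsilon,b)$. Hence $\tilde\sigma(b^\pm)\to\sigma(b^\pm)$ as $\|\tilde\sigma-\sigma\|\to0$.
\end{proof}

The basic polygon is given by the step function
$$\sigma^*(t):=\sum_{n\in\Z,\ n\ge t}e^{-n}=Se^{-\lceil t\rceil},\qquad S:=\frac e{e-1}.$$

\begin{lemma}\label{coarse}
There are $\delta\in(0,\frac14)$ and $\eta>0$ for which the intervals $I_n:=[n-\delta,n+\delta]$ have the following properties.
\begin{enumerate}
\item For $\sigma=\sigma^*$, $a\in I_{-1}$ and $c\in I_1\cup\{\infty\}$, we have $D(a,b,c)\ge\frac14$ if $b\in[-\delta,0)$, and $D(a,b,c)\le-\frac14$ if $b\in(0,\delta]$.
\item If $\sigma\in\mathcal S$ and $\|\sigma-\sigma^*\|\le\eta$, then $I_n$ is $\eta$-trapping between $I_{n-1}$ and $I_{n+1}$ for $n=0,1$, and
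\begin{equation}\label{junction}
g(-\tfrac\delta4,\delta,c)+\eta\le\frac\delta{10}\le g(-\tfrac\delta4,0,\delta)-\eta\qquad\text{for all }c\in I_1.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\sigma^*$ equals $S$ on $(-1,0]$ and $S/e=S-1$ on $(0,1]$. In the situation of (1), $m(a,b)=S+O(\delta)$, and $m(b,c)$ is $S/e+O(\delta)$ or $0$. Up to $O(\delta)$, the value of $D$ is therefore $1$ or $S$ when $b<0$. It is $-1$ or $-\frac{e-2}{e-1}<-0.4$ when $b>0$. This proves (1) for small $\delta$.

Since $\sigma^*(t+1)=\sigma^*(t)/e$, both $I_0$ and $I_1$ are $\frac1{4e}$-trapping for $\sigma^*$. Also $m(-\frac\delta4,\delta)=S/e+\frac15$, so for $\sigma^*$ we get
$$g(-\tfrac\delta4,0,\delta)=\frac\delta5,\qquad g(-\tfrac\delta4,\delta,c)\le\frac{5\delta}4\Bigl(\frac15+O(\delta)\Bigr)^2=\frac\delta{20}+O(\delta^2).$$
Fix a small $\delta$. Part (2) follows from lemma \ref{stable} and the continuity of the averages.
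\end{proof}

The numbers $\delta$ and $\eta$ are fixed from now on.

\subsection{Splitting a window}

\begin{lemma}\label{fine}
For every $N\ge2$ there are a positive trigonometric polynomial $P_N$ of period $2$, a number $\eta_N>0$, an interval $J^N\subset I_0$ and disjoint intervals $J_1^N,\dots,J_N^N\subset I_1$ with the following properties.
\begin{enumerate}
\item The function $\sigma^N(t):=\int_t^\infty e^{-\tau}P_N(\tau)\,d\tau$ satisfies $\|\sigma^N-\sigma^*\|\le\eta/2$.
\item If $\sigma\in\mathcal S$ and $\|\sigma-\sigma^N\|\le\eta_N$, then $J^N$ is $\eta_N$-trapping between $I_{-1}$ and $I_1\cup\{\infty\}$, and each $J_i^N$ is $\eta_N$-trapping between $J^N$ and $J^N+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Part 1: a step function.} Let $m_0$ be the average of $\sigma^*$ on $[0,2]$. On this interval $\sigma^*=m_0+Z'$ away from the jumps, where $Z(t)=\frac1{2e}\min\{t,2-t\}$. Take a small $\varepsilon\in(0,\delta)$ and points
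$$1-\varepsilon=b_1<b_2<\dots<b_N=1+\varepsilon.$$
Let $E(t):=h\sqrt{t(2-t)}$, with $h>0$ chosen so that $E=Z$ at $1\pm\varepsilon$. The function $E$ is strictly concave, and
\begin{equation}\label{ellipse}
2E'(t)=\frac{E(t)}t-\frac{E(t)}{2-t}.
\end{equation}
Let $\hat Z$ be the piecewise linear interpolant of $E$ at $0,b_1,\dots,b_N,2$. It is concave and equals $Z$ outside $(b_1,b_N)$. Put $\hat\sigma:=m_0+\hat Z'$ on $(0,2]$, using left derivatives, and extend it by $\hat\sigma(t+2)=e^{-2}\hat\sigma(t)$.

Then $\hat\sigma$ is a positive non-increasing step function. It equals $\sigma^*$ at distance more than $\varepsilon$ from the odd integers, so $\|\hat\sigma-\sigma^*\|=O(\varepsilon)$. Choose $\varepsilon$ so small that $\|\hat\sigma-\sigma^*\|\le\eta/4$ and that lemma \ref{coarse}(1) holds for $\hat\sigma$ with $\frac18$ in place of $\frac14$.

For $\hat\sigma$ we have
$$D(0,b,2)=2\hat Z'(b)-\frac{\hat Z(b)}b+\frac{\hat Z(b)}{2-b}.$$
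By \eqref{ellipse}, the one-sided limits of this expression at $b_i$ are $2(\hat Z'(b_i\pm0)-E'(b_i))$. By strict concavity, the left limit is positive and the right limit is negative. Choose small disjoint intervals $J_i^N\subset I_1$ centered at the $b_i$, such that $D(0,\cdot,2)$ is positive at their left endpoints and negative at their right endpoints.

Next choose an interval $J^N\subset I_0$ centered at $0$, so short that these signs persist when $0$ and $2$ are replaced by any $a\in J^N$ and $c\in J^N+2$. All the trapping statements in (2) now hold for $\hat\sigma$ with a positive margin, and $\hat\sigma$ is continuous at all the endpoints. By lemma \ref{stable}, they hold with a uniform margin on a neighborhood of $\hat\sigma$ in $\mathcal S$.

\medskip
\textit{Part 2: smoothing.} The measure $-e^t\,d\hat\sigma(t)$ is positive and $2$-periodic. Add $1/n$ to its $n$-th Fej\'er mean. This gives positive trigonometric polynomials $P$ which converge weakly to the measure as $n\to\infty$. The functions $\int_t^\infty e^{-\tau}P(\tau)\,d\tau$ converge to $\hat\sigma(t)$ at its points of continuity, and they are uniformly bounded on $[-2,3]$. So they converge in $L^1[-2,3]$. Take $P_N$ with $n$ large, and then take $\eta_N$ small.
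\end{proof}

\subsection{Slope functions}
We now put all the $\sigma^N$ into one function. For a decreasing function $\sigma:[1,\infty)\to(0,\infty)$ and an even integer $k\ge4$, define $\sigma_k\in\mathcal S$ by $\sigma_k(t):=e^k\sigma(k+t)$.

\begin{definition}
Such a $\sigma$ is a {\em slope function} if:
\begin{enumerate}
\item[(S1)] $\|\sigma_k-\sigma^*\|\le\eta$ for all large even $k$.
\item[(S2)] For every $N\ge2$ there are arbitrarily large even $K$ such that $\|\sigma_k-\sigma^N\|\le\eta_N$ for all even $k\in[K,2K]$.
\end{enumerate}
\end{definition}

\noindent\textbf{Remark}: Monotonicity gives $2\sigma_k(0)\le\|\sigma_k\|$. So (S1) implies $\sigma(t)\lesssim e^{-t}$, and the $\sigma_k$ are uniformly bounded.

\medskip
Fix a sequence $N_1,N_2,\dots$ of integers $\ge2$ in which each such integer occurs infinitely often. Put $Q_j:=P_{N_j}$ and $Q_0:=0$. Given numbers $0=R_1<R_2<\cdots$, define for $\re z>0$
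$$\chi_j(z):=\frac z{z+R_j},\qquad f_j(z):=\int_z^{z+\infty}e^{-\tau}\chi_j(\tau)\bigl(Q_j(\tau)-Q_{j-1}(\tau)\bigr)\,d\tau.$$
These functions are holomorphic, and $|\chi_j(z)|\le|z|/R_j$ for $j\ge2$. Hence there are $C_j,d_j\ge1$, independent of the $R_i$, such that
\begin{equation}\label{fj}
|f_j(z)|\le\frac{C_j}{R_j}\,e^{-\frac12\re z+d_j|\im z|}\qquad(j\ge2).
\end{equation}
The same bound holds for $j=1$ without the denominator.

\begin{prop}\label{slope}
If $(R_j)$ increases fast enough, then $\sigma:=\sum_jf_j$ is a real-analytic slope function with $\sigma'<0$.
\end{prop}
\begin{proof}
For fast enough growth, $\sum f_j$ converges locally uniformly in the half-plane, $\sum_{j\ge2}\sup_\R(Q_j+Q_{j-1})/R_j<\infty$, and $R_{j+1}/R_j\to\infty$. Summation by parts then gives
$$\sigma(t)=\int_t^\infty e^{-\tau}\sum_jw_j(\tau)Q_j(\tau)\,d\tau,\qquad w_j(t):=\chi_j(t)-\chi_{j+1}(t)=\frac{t(R_{j+1}-R_j)}{(t+R_j)(t+R_{j+1})}.$$
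The $w_j$ are positive and their sum is $1$, so $\sigma'<0$.

We have $|(\log w_j)'(t)|\le1/t$. Since the $Q_j$ have period $2$, it follows that for even $k\ge4$ and $t\in[-2,3]$,
$$\Bigl|\sigma_k(t)-\sum_jw_j(k)\sigma^{N_j}(t)\Bigr|\le\sup_N\int_{-2}^\infty e^{-\tau}\bigl(e^{|\tau|/(k-2)}-1\bigr)P_N(\tau)\,d\tau.$$
The right side tends to $0$ as $k\to\infty$, because $\int_0^2P_N\le e^2\sigma^N(0)\le e^2\|\sigma^N\|$ is bounded in $N$. Now (S1) follows from lemma \ref{fine}(1) and the convexity of the norm.

Let $K_j$ be an even integer nearest to $\sqrt{R_jR_{j+1}}$. The minimum of $w_j$ on $[K_j,2K_j]$ tends to $1$. So $\|\sigma_k-\sigma^{N_j}\|\to0$ as $j\to\infty$, uniformly over even $k\in[K_j,2K_j]$. Restricting to the indices with $N_j=N$ gives (S2).
\end{proof}

\section{Shadowing -- chains of windows and longest polygons}\label{sec-shadow}
In this section we work in a true table. We describe a finite set of strict inequalities which forces billiard orbits to visit prescribed arcs.

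\subsection{Frames and chains}

\begin{lemma}\label{monotone}
If $A',A,B,C,C'\in\partial\Omega$ are in cyclic order (coincidences allowed), then $G(A',B,C')\ge G(A,B,C)$.
\end{lemma}
\begin{proof}
In the convex quadrilateral $ABCC'$, the sum of the diagonals is at least the sum of two opposite sides: $|AC|+|BC'|\ge|BC|+|AC'|$. This says $G(A,B,C')\ge G(A,B,C)$. The argument for $A'$ is the same.
\end{proof}

\begin{definition}\label{frame}
Take four disjoint arcs $W_-,V_-,V_+,W_+$ in counterclockwise order, a number $\lambda>0$ and an integer $q>2L/\lambda$. The {\em free arc} $U$ runs counterclockwise from the first point of $W_+$ to the last point of $W_-$. Let $X_\pm\in W_\pm$ be its endpoints. These data form a {\em frame} if there are $Y_\pm,Z_\pm$ such that $X_\pm,Y_\pm,Z_\pm$ are distinct, lie in this order along $W_\pm$, and satisfy
\begin{equation}\label{frameineq}
G(A,X_\pm,Z_\pm)<\lambda<G(X_\pm,Y_\pm,Z_\pm)\qquad\text{for all }A\in V_\pm.
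\end{equation}
\end{definition}

\begin{definition}\label{chain}
Fix a frame. A {\em chain} of length $r$ is a sequence of disjoint arcs $\Delta_1,\dots,\Delta_r$, called {\em windows}, placed in counterclockwise order in $\partial\Omega\setminus U$, such that:
\begin{enumerate}
\item $\Delta_1\subset V_-$ and $\Delta_r\subset V_+$.
\item Put $\Delta_0:=W_-$ and $\Delta_{r+1}:=W_+$. For $1\le i\le r$, $A\in\Delta_{i-1}$ and $C\in\Delta_{i+1}$, the function $B\mapsto|AB|+|BC|$ has positive inward derivative at both endpoints of $\Delta_i$.
\end{enumerate}
A family of chains is {\em separated} if any two different members of equal length have disjoint windows in some position.
\end{definition}

\noindent\textbf{Remark}: These conditions are strict inequalities on compact sets, and they involve only points and tangents. So a frame, together with a finite separated family of chains, persists under $C^1$-small perturbations of the parametrized boundary, with the same $\lambda$ and $q$.

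\begin{definition}
An orbit {\em follows} a sequence of chains if its points of reflection split into consecutive blocks, one for each chain, of the following form: one point in each window of the chain, in order, and then at least one and at most $q$ points of $U$.
\end{definition}

\subsection{The shadowing lemma}

\begin{prop}\label{shadow}
Let $\Omega$ be a strictly convex table with a frame. Every two-sided sequence of chains is followed by an orbit of $T_\Omega$.
\end{prop}
\begin{proof}
Suppose first that the sequence has period $p$. Consider the closed polygonal lines which go $p$ times around the table in the following way. On the $j$-th turn there is one vertex in each window of the $j$-th chain. After these come any finite number of vertices in $U$, possibly none, in weakly counterclockwise order. We call the latter {\em free}. We maximize
$$\text{length}-\lambda\cdot\#\{\text{free vertices}\}.$$
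The length is at most $pL$, and lines without free vertices have a positive value. So only lines with at most $pL/\lambda$ free vertices compete, and a maximizer exists by compactness. Fix one.

Deleting a free vertex or inserting a new one cannot increase the value. Thus:
\begin{enumerate}
\item[(a)] $G(A,B,C)\ge\lambda$ if $B$ is a free vertex with neighbors $A$ and $C$.
\item[(b)] $G(A,Y,C)\le\lambda$ if $A,C$ are consecutive vertices and $Y\in U$ lies between them.
\end{enumerate}
By (a) and the disjointness of the windows, consecutive vertices are distinct.

\medskip
\textit{Claim 1}: Each turn has free vertices. The first lies in $W_+\setminus\{X_+\}$ and the last lies in $W_-\setminus\{X_-\}$.

\textit{Proof}: Let $A\in V_+$ be the vertex in the last window, and let $B_1,B_2$ be the next two vertices. Suppose $B_1$ is not on the arc from $X_+$ to $Z_+$. Then lemma \ref{monotone} gives
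$$G(A,Y_+,B_1)\ge G(X_+,Y_+,Z_+)>\lambda,$$
contrary to (b). So $B_1$ is on that arc, and in particular it is free.

Suppose $B_1=X_+$. The same argument, applied to the pair $B_1,B_2$, shows that $B_2$ is also on that arc. Then $G(A,B_1,B_2)\le G(A,X_+,Z_+)<\lambda$, contrary to (a). The last free vertex is treated symmetrically.

\medskip
\textit{Claim 2}: The maximizer is a billiard orbit, with at most $q$ free vertices in each turn.

\textit{Proof}: By claim 1, a vertex in a window $\Delta_i$ has its neighbors in $\Delta_{i-1}$ and $\Delta_{i+1}$, also for $i=1$ and $i=r$. By definition \ref{chain}(2) and maximality, it is interior to $\Delta_i$. The free vertices of a turn are distinct and interior to $U$. Hence each vertex can be moved in both directions, and the derivative of the length with respect to it vanishes. This is the law of reflection.

The part of the line between two successive chains has length at most $L$. Sum $\lambda\le G(A,B,C)\le|AB|+|BC|$ over its free vertices. This shows that there are at most $2L/\lambda<q$ of them.

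\medskip
Now take an arbitrary sequence. Consider the points of $\mathbb A$ whose orbits follow the chains numbered $-n,\dots,n$, with block $0$ starting at time $0$. They form a compact set, since each block has finitely many possible lengths. This set is non-empty by the periodic case, and it decreases with $n$. A point of the intersection has the required orbit.
\end{proof}

\subsection{Entropy}

\begin{cor}\label{entropy}
Let $\Omega$ be a strictly convex table with a frame, and let $\mathcal C$ be a finite separated family of chains of length $r$. Then
$$\htop(T_\Omega)\ge\frac{\log\#\mathcal C}{r+q}.$$
\end{cor}
\begin{proof}
Let $\varepsilon>0$ be the least distance between two disjoint arcs taken from $U$ and the windows of $\mathcal C$. For each word in $\mathcal C^p$ choose an orbit which follows it, starting at time $0$. Suppose that the first $p(r+q)$ points of reflection of two of these orbits stay at distance less than $\varepsilon$. Then the two orbits visit $U$ at the same times, so their blocks are aligned. Since $\mathcal C$ is separated, the two words are equal. We have found $(\#\mathcal C)^p$ orbit segments of length $p(r+q)$ which are pairwise $\varepsilon$-separated.
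\end{proof}

\section{Tables with a ladder have many chains}\label{sec-ladder}

\begin{definition}\label{ladder}
A table has a {\em ladder} at $O\in\partial\Omega$ if there are a slope function $\sigma$, a constant $\alpha>0$, a positive continuous function $v$, and regular $C^1$ parametrizations $\gamma_\pm:[t_0,\infty)\to\partial\Omega$ of the two sides of $O$, such that as $t\to\infty$:
\begin{enumerate}
\item $\gamma_\pm(t)\to O$ and $|\gamma_\pm'(t)|=(1+o(1))v(t)$.
\item $v(t+\tau)/v(t)\to1$, uniformly for bounded $\tau$.
\item The angle $\theta_\pm(t)$ between the tangents at $\gamma_\pm(t)$ and at $O$ is $(1+o(1))\alpha\sigma(t)$.
\end{enumerate}
We let $\gamma_-$ be the side which precedes $O$ in the counterclockwise direction.
\end{definition}

\subsection{Comparing the table with the model}

\begin{lemma}\label{compare}
Suppose that $\Omega$ has a ladder, and let $\gamma$ be $\gamma_+$ or $\gamma_-$. For even $k$ and $-2\le a<b<c\le3$, put $A=\gamma(k+a)$, $B=\gamma(k+b)$ and $C=\gamma(k+c)$. Compute $D$ and $g$ from $\sigma_k$. Then as $k\to\infty$, uniformly in $a,b,c$:
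\begin{enumerate}
\item The derivative of $|AB|+|BC|$ with respect to $b$ has the sign of $D(a,b,c)+o(1)$.
\item If $|b|\le1$, the same holds with $c=\infty$ when $C$ is any point on the other side of $O$ with parameter in $[k-1,k+1]$.
\item $G(A,B,C)=\frac12\alpha^2e^{-2k}v(k)\bigl(g(a,b,c)+o(1)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the tangent at $O$ as the horizontal axis, and write $\theta$ for $\theta_\pm$. The horizontal and vertical extents of the chord $AB$ are the integrals of $|\gamma'|\cos\theta$ and $|\gamma'|\sin\theta$ over $[k+a,k+b]$. Since the $\sigma_k$ are uniformly bounded, the chord has length $(1+o(1))v(k)(b-a)$ and inclination $\alpha e^{-k}(m(a,b)+o(1))$. The same holds for $BC$. So the angles $\beta_1,\beta_2\ge0$ which $AB$ and $BC$ make with the tangent at $B$ are
$$\beta_1=\alpha e^{-k}\bigl(m(a,b)-\sigma_k(b)+o(1)\bigr),\qquad\beta_2=\alpha e^{-k}\bigl(\sigma_k(b)-m(b,c)+o(1)\bigr).$$
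The derivative in (1) equals $|\gamma'|(\cos\beta_1-\cos\beta_2)$. It has the sign of $\beta_2-\beta_1$, which proves (1). Part (3) follows from the law of cosines, which gives
$$G(A,B,C)=(1+o(1))\frac{|AB|\,|BC|}{2(|AB|+|BC|)}(\beta_1+\beta_2)^2.$$

For (2) we must show that $BC$ has inclination $o(e^{-k})$. Condition (2) of definition \ref{ladder} implies $\int_t^{t+\ell}v=o\bigl(\int_t^\infty v\bigr)$ for every fixed $\ell$. Hence the slope of the chord from $O$ to $\gamma_\pm(t)$ is at most a constant times
$$\frac{\int_t^\infty v(\tau)e^{-\tau}d\tau}{\int_t^\infty v(\tau)\,d\tau}\le e^{-t}\bigl(o(1)+e^{-\ell}\bigr).$$
As $\ell$ is arbitrary, this slope is $o(e^{-t})$. The slope of $BC$ is a weighted average of the slopes of $BO$ and $OC$, and (2) follows.
\end{proof}

\subsection{Construction of the chains}

\begin{prop}\label{many}
A table with a ladder has a frame with the following property. For every $N\ge2$ there are arbitrarily large $r$ for which there is a finite separated family of at least $N^{r/4}$ chains of length $r$.
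\end{prop}
\begin{proof}
Choose an even $k_0$ so large that for all even $k\ge k_0$ we have $\|\sigma_k-\sigma^*\|\le\eta$, and the errors $o(1)$ in lemma \ref{compare} are less than $\eta$. Put
$$W_\pm:=\gamma_\pm(k_0+I_0),\qquad V_\pm:=\gamma_\pm(k_0+I_1),\qquad\lambda:=\tfrac12\alpha^2e^{-2k_0}v(k_0)\cdot\tfrac\delta{10},$$
and take any integer $q>2L/\lambda$. Then $X_\pm=\gamma_\pm(k_0+\delta)$. With $Y_\pm:=\gamma_\pm(k_0)$ and $Z_\pm:=\gamma_\pm(k_0-\frac\delta4)$, inequality \eqref{frameineq} follows from \eqref{junction} and lemma \ref{compare}(3). So we have a frame.

Fix $N$. Take $K>k_0$ as in (S2), so large that the errors in lemma \ref{compare} are less than $\eta_N$ for $k\ge K$. On each side of $O$ choose one window at each level $n$ with $k_0<n\le2K$:
\begin{itemize}
\item $\gamma_\pm(n+I_0)$ if $n<K$;
\item $\gamma_\pm(n+J^N)$ if $n\ge K$ and $n$ is even;
\item any one of the $N$ arcs $\gamma_\pm(n-1+J^N_i)$ if $n>K$ and $n$ is odd.
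\end{itemize}
List the windows counterclockwise. The levels increase from $k_0+1$ to $2K$ along $\gamma_-$, and then decrease from $2K$ to $k_0+1$ along $\gamma_+$.

We check definition \ref{chain}(2). Every window of level $n$ lies in $\gamma_\pm(n+I_0)$. So for $n<K$ the condition follows from lemma \ref{coarse}(2) and lemma \ref{compare}(1). For $K\le n<2K$ it follows from lemma \ref{fine}(2) and lemma \ref{compare}(1). At level $2K$ one neighbor is on the other side of $O$. There we use the case $c=\infty$ of lemma \ref{fine}(2), together with lemma \ref{compare}(2).

The chains have length $r=2(2K-k_0)\le4K$. On each side there are $K/2$ levels with $N$ disjoint choices. This gives a separated family of $N^K\ge N^{r/4}$ chains.
\end{proof}

\section{Regularity of the boundary}\label{sec-reg}

\subsection{Ladders in non-quasianalytic classes}
We need to compress the half-line $t\ge1$ into a bounded interval, at a rate which the given weight allows.

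\begin{lemma}\label{compress}
Let $M$ be a weight which satisfies \eqref{nqa}. There is a real-analytic function $x:[1,\infty)\to(0,\infty)$, decreasing to $0$, with the following properties.
\begin{enumerate}
\item The function $v:=-x'$ is positive and decreasing, and $t^2v(t)$ is increasing. In particular, $v$ satisfies definition \ref{ladder}(2).
\item For every $d\ge1$ there is a constant $C(d)$ as follows. If $f$ is holomorphic for $\re z>0$ and $|f(z)|\le e^{-\frac12\re z+d|\im z|}$, then
$$\bigl|(f\circ x^{-1})^{(k)}(x(t))\bigr|\le C(d)\,k!\,M_k\,e^{-t/12}\qquad(k\ge0,\ t\ge1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{nqa} and the condensation test, $\sum_j1/\rho_{2^j}<\infty$. So $\rho_k\to\infty$, and we can choose a summable sequence $a_j>0$ with $a_j\rho_{2^j}\to\infty$. Put
$$x(z):=\sum_{j\ge0}\frac{a_j}{1+2^{-j}z},\qquad v(z)=\sum_{j\ge0}\frac{2^{-j}a_j}{(1+2^{-j}z)^2},\qquad\omega(t):=tv(t).$$
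Part (1) holds term by term.

\medskip
\textit{Claim 1}: For every $\Gamma\ge1$ there is a constant $C_\Gamma$ such that $\omega(t)^{-k}\le C_\Gamma(4/\Gamma)^kM_ke^{t/4}$ for all $k\ge0$ and $t\ge1$.

\textit{Proof}: For $2^j\le t<2^{j+1}$, the $j$-th term gives $\omega(t)\ge\frac29a_j$. Hence $\omega(t)\rho_{\lfloor t\rfloor}\to\infty$. Since $\rho_i$ increases to infinity, for all large $i$ we have $1/\omega(t)\le\rho_i/\Gamma$ on $[1,i]$. Because $t\omega(t)$ is increasing, this yields
$$\frac1{\omega(t)}\le\frac{\rho_i}\Gamma\max\Bigl\{1,\frac ti\Bigr\}\le\frac{4\rho_i}\Gamma\max\Bigl\{1,\frac t{4i}\Bigr\}\qquad(t\ge1).$$
For the finitely many remaining $i$ the same holds up to a constant factor, as $1/\omega(t)\le t/\omega(1)$. Multiply over $i=1,\dots,k$. The product of the last factors has the form $(t/4)^n/n!$, which is at most $e^{t/4}$.

\medskip
\textit{Claim 2}: For $0<\varepsilon\le\frac1{10}$, the function $x^{-1}$ extends holomorphically to the disc of radius $\varepsilon\omega(t)/2$ about $x(t)$, with values in the disc $|z-t|<\varepsilon t$.

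\textit{Proof}: If $|z-t|\le t/10$, then $(1+2^{-j}z)/(1+2^{-j}t)$ is within $\frac1{10}$ of $1$ for every $j$. So $|v(z)-v(t)|\le\frac14v(t)$, and on the circle $|z-t|=\varepsilon t$ we get
$$|x(z)-x(t)+v(t)(z-t)|\le\tfrac14\varepsilon\omega(t).$$
Let $|w-x(t)|<\varepsilon\omega(t)/2$. By Rouch\'e's theorem, $x(z)-w$ has exactly one zero inside the circle, counted with multiplicity. The claim follows.

\medskip
Take $\varepsilon=1/(10d)$. Then $|f(z)|\le e^{-t/3}$ for $|z-t|\le\varepsilon t$. By claim 2 and Cauchy's estimate, the derivative in (2) is at most
$$k!\,\bigl(2/(\varepsilon\omega(t))\bigr)^ke^{-t/3}.$$
Claim 1 with $\Gamma=8/\varepsilon$ completes the proof.
\end{proof}

\begin{prop}\label{example}
Let $M$ be a weight which satisfies \eqref{nqa}, and let $x(t)$ be as in lemma \ref{compress}. There are a slope function $\sigma$ and an even $C^\infty$ function $F$ on $[-x(1),x(1)]$ such that:
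\begin{enumerate}
\item $F'(x(t))=\sigma(t)$, and $F$ vanishes to infinite order at $0$.
\item $|F^{(k)}|\le Ck!M_k$ for some $C$ and all $k$. Away from $0$, $F$ is real-analytic and $F''>0$.
\item For small $b>0$, the set $\Omega=\{(\xi,y):F(\xi)+y^2\le b^2\}$ is a strictly convex table of class $C\{M\}$ with a ladder. Its boundary is real-analytic and positively curved except at $(0,\pm b)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\sigma=\sum f_j$ from proposition \ref{slope}, with $R_j$ so large that also $\sum_{j\ge2}C_jC(d_j)/R_j<\infty$. By \eqref{fj} and lemma \ref{compress},
$$\bigl|(\sigma\circ x^{-1})^{(k)}(x(t))\bigr|\le Ck!M_ke^{-t/12}.$$
So all the derivatives of $\sigma\circ x^{-1}$ tend to $0$ at the origin, and its odd extension is smooth. Let $F$ be the primitive of this extension with $F(0)=0$. Parts (1) and (2) follow, because $M_k$ is non-decreasing and $\sigma'$ and $x'$ are both negative.

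Let $0<b^2<F(x(1))$. The function $\Phi:=F(\xi)+y^2-b^2$ is strictly convex. Its zero set is a regular closed curve inside the strip $|\xi|<x(1)$. The curvature of this curve is a positive multiple of $4y^2F''(\xi)+2F'(\xi)^2$, which vanishes only for $\xi=0$.

Near $O=(0,-b)$ the boundary is the graph of $-\sqrt{b^2-F}$, with slope $(1+o(1))F'/(2b)$. Let $\gamma_\pm(t)$ be the point of this graph over $\pm x(t)$. Definition \ref{ladder} holds with $v=-x'$ and $\alpha=1/(2b)$.
\end{proof}

\subsection{Tables with a ladder are dense in $\mathcal F$}
Let $\mathcal F_+\subset\mathcal F$ consist of the tables with $u''+u>0$ for all $\varphi\ne0$. This is a $G_\delta$ subset, and its members are strictly convex.

\begin{prop}\label{dense}
The tables in $\mathcal F_+$ which have a ladder are dense in $\mathcal F$.
\end{prop}
\begin{proof}
Let $u$ define a table in $\mathcal F$, and put $k:=u''+u$. Take $F$ from proposition \ref{example}, for any one weight satisfying \eqref{nqa}. Choose a smooth periodic function $\psi$ which equals $F''$ near $0$ and is positive away from $0$. Choose also a smooth $\zeta:\R\to[0,1]$ which vanishes near $0$ and equals $1$ outside $[-1,1]$. Since $k$ vanishes to infinite order at $0$, the periodic functions
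$$k_\varepsilon(\varphi):=\zeta(\varphi/\varepsilon)k(\varphi)+\varepsilon\psi(\varphi)\qquad(|\varphi|\le\pi)$$
converge to $k$ in $C^\infty$ as $\varepsilon\to0$.

A function has the form $u''+u$ with $u$ periodic exactly when its integral against $e^{i\varphi}$ vanishes. For $k_\varepsilon$ this integral tends to $0$. Fix a closed interval on which $k>0$. Take two bump functions supported in it whose integrals against $e^{i\varphi}$ are linearly independent over $\R$. By subtracting small multiples of them from $k_\varepsilon$, we obtain functions $\tilde k_\varepsilon\to k$ for which the integral vanishes. For small $\varepsilon$ they are positive away from $0$, and they equal $\varepsilon F''$ near $0$.

Solve $u_\varepsilon''+u_\varepsilon=\tilde k_\varepsilon$, with the same first Fourier coefficients as $u$. Then $u_\varepsilon\to u$ in $C^\infty$, so $u_\varepsilon$ defines a table in $\mathcal F_+$.

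Along the boundary of this table, arclength has a smooth positive derivative with respect to $\varphi$. The tangent turns at the rate
$$\frac{u_\varepsilon\,(u_\varepsilon''+u_\varepsilon)}{u_\varepsilon^2+(u_\varepsilon')^2}=(\alpha+o(1))F''(\varphi)\qquad(\varphi\to0)$$
for some $\alpha>0$. Let $\gamma_\pm(t)$ be the boundary point with polar angle $\pm x(t)$. Its speed is asymptotic to a constant multiple of $-x'(t)$, with the same constant on both sides. The angle $\theta_\pm(t)$ is $(\alpha+o(1))F'(x(t))=(\alpha+o(1))\sigma(t)$. This is a ladder.
\end{proof}

\subsection{Tables without infinitely flat points}
Parametrize the boundary of a strictly convex table by arclength. An interior point of $\mathbb A$ is determined by two consecutive points of reflection $s_0,s_1$. The coordinates $(s_0,s_1-s_0)$ identify $\mathbb A$ homeomorphically with $(\R/L\Z)\times[0,L]$. Let $d(s_0,s_1)$ be the length of the chord, and give the interior of $\mathbb A$ the Riemannian metric
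\begin{equation}\label{metric}
\frac{ds_0^2+ds_1^2}{d(s_0,s_1)^2}.
\end{equation}

\begin{prop}\label{lipschitz}
Suppose that $\Omega_0$ has no infinitely flat point. There is $\Lambda\ge1$ such that every table $\Omega$ near $\Omega_0$ is strictly convex, and $T_\Omega$ is $\Lambda$-Lipschitz for the metric \eqref{metric}.
\end{prop}
\begin{proof}
By compactness, there is an $n$ for which $\sum_{i\le n}|\kappa^{(i)}|$ has a positive lower bound on $\partial\Omega_0$. The same is true for nearby tables, so they are strictly convex. All the constants below are uniform on a small neighborhood of $\Omega_0$.

\medskip
\textit{Claim 1}: There are $C,\ell_0>0$ such that $\max_J\kappa\le C|J|^{-1}\int_J\kappa$ for all arcs $J$ of length $|J|\le\ell_0$.

\textit{Proof}: Let $p$ be the Taylor polynomial of $\kappa$ of degree $n$ at an endpoint of $J$. All norms on polynomials of degree at most $n$ on $[0,1]$ are equivalent. After rescaling, this gives
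$$|J|^{-1}\int_J|p|\asymp\max_J|p|\gtrsim|J|^n.$$
Since $\kappa\ge0$ and $\kappa-p=O(|J|^{n+1})$ on $J$, the claim follows.

\medskip
\textit{Claim 2}: If $\ell_0$ is small and $|J|\le\ell_0$, then both angles between $J$ and its chord are $\asymp\int_J\kappa$.

\textit{Proof}: Let $J=[s_0,s_1]$, and let $\vartheta$ be the angle at $s_0$. Then $d(s_0,s_1)\asymp|J|$ and
$$d(s_0,s_1)\sin\vartheta=\int_J\sin\Bigl(\int_{s_0}^s\kappa\Bigr)ds\asymp\int_J(s_1-s)\kappa(s)\,ds.$$
By claim 1, the part of $J$ within $|J|/(2C)$ of $s_1$ carries at most half of $\int_J\kappa$. So the last integral is $\asymp|J|\int_J\kappa$. The other angle is treated in the same way.

\medskip
Let $s_0,s_1,s_2$ be consecutive points of reflection, with angles $\vartheta_0,\vartheta_1,\vartheta_2$ and chord lengths $d_0,d_1$. Differentiating the law of reflection $\partial_2d(s_0,s_1)+\partial_1d(s_1,s_2)=0$ and dividing by $\sin\vartheta_1$ gives
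\begin{equation}\label{jacobi}
\frac{\sin\vartheta_0}{d_0}\,ds_0+\Bigl(\frac{\sin\vartheta_1}{d_0}+\frac{\sin\vartheta_1}{d_1}-2\kappa(s_1)\Bigr)ds_1+\frac{\sin\vartheta_2}{d_1}\,ds_2=0.
\end{equation}
It is enough to prove
\begin{equation}\label{comparable}
\sin\vartheta_0\asymp\sin\vartheta_1\asymp\sin\vartheta_2,\qquad d_0\asymp d_1,\qquad\kappa(s_1)d_0\lesssim\sin\vartheta_1.
\end{equation}
Indeed, \eqref{jacobi} then gives $|ds_2|\lesssim|ds_0|+|ds_1|$, which bounds the derivative of $T_\Omega$ in the metric \eqref{metric}.

By smoothness and the strict convexity of $\Omega_0$, the length of a chord tends to $0$ if and only if the sine of either of its angles does, uniformly for nearby tables. So \eqref{comparable} holds when $d_0$ is bounded away from $0$.

When $d_0$ is small, the two chords cut off adjacent arcs $J_0,J_1$ of total length at most $\ell_0$. The chords share the angle $\vartheta_1$. By claim 2, the three sines and the two integrals $\int_{J_i}\kappa$ are therefore all comparable. Claim 1 for $J_0$ gives the last estimate in \eqref{comparable}. Claim 1 for $J_0\cup J_1$ gives
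$$\int_{J_i}\kappa\lesssim\frac{|J_i|}{|J_0|+|J_1|}\int_{J_0\cup J_1}\kappa\qquad(i=0,1).$$
Hence $|J_0|\asymp|J_1|$, and so $d_0\asymp d_1$.
\end{proof}

\section{Proof of the main results}
The following facts are now available.
\begin{enumerate}
\item In a strictly convex table with a frame, \textbf{every sequence of chains is followed by an orbit} (proposition \ref{shadow}).
\item A finite separated family of chains gives a \textbf{lower bound for the entropy which survives perturbation} (corollary \ref{entropy} and the remark after definition \ref{chain}).
\item A table with a ladder has \textbf{one frame with $N^{r/4}$ separated chains of length $r$}, for every $N$ and for arbitrarily large $r$ (proposition \ref{many}).
\item \textbf{Ladders exist} in every non-quasianalytic class, and densely in $\mathcal F$ (propositions \ref{example} and \ref{dense}).
\item Without infinitely flat points, \textbf{the billiard map is Lipschitz} in an adapted metric (proposition \ref{lipschitz}).
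\end{enumerate}

\medskip
\noindent\textbf{\underline{Proof of theorem \ref{main}:}}
Take the table of proposition \ref{example} for $M_k=k!$. It satisfies part (1). We prove parts (2) and (3) for every strictly convex table with a ladder.

\underline{Step 1:} $\htop(T_\Omega)=\infty$.

\underline{Proof:} By proposition \ref{many}, a single frame has finite separated families $\mathcal C_j$ of chains of lengths $r_1<r_2<\cdots$, with $\log\#\mathcal C_j\ge jr_j$. Corollary \ref{entropy} gives $\htop(T_\Omega)\ge jr_j/(r_j+q)$ for all $j$.

\underline{Step 2:} Let $\mathcal C:=\bigcup_j\mathcal C_j$, with the discrete topology. There is a Bernoulli measure $\mathbb P$ on $\mathcal C^\Z$ of infinite entropy, for which the length of a letter has finite mean.

\underline{Proof:} Give $\mathcal C_j$ total mass $p_j$ proportional to $1/(j^2r_j)$, spread uniformly. Then $\sum p_jr_j<\infty$. The entropy is at least $\sum p_j\log\#\mathcal C_j\gtrsim\sum1/j=\infty$.

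\underline{Step 3:} Let $\mathcal X\subset\mathcal C^\Z\times\mathbb A$ consist of the pairs $(\underline\Delta,z)$ such that the orbit of $z$ follows $\underline\Delta$, with block $0$ starting at time $0$. Let $\tau$ be the length of that block. Let $\widehat T:\mathcal X\to\mathcal X$ shift $\underline\Delta$ and send $z$ to $T_\Omega^\tau z$. Then $\widehat T$ has an ergodic invariant probability $\nu$ which projects to $\mathbb P$.

\underline{Proof:} The set $\mathcal X$ is closed. The function $\tau$ is locally constant, since each window is disjoint from $U$. So $\widehat T$ is continuous. By proposition \ref{shadow}, the fibers of $\mathcal X$ over $\mathcal C^\Z$ are non-empty and compact. A measurable selection gives a probability on $\mathcal X$ which projects to $\mathbb P$.

The Ces\`aro averages of its images under $\widehat T$ also project to $\mathbb P$. They are tight, because $\mathbb A$ is compact. A weak limit is invariant and projects to $\mathbb P$. As $\mathbb P$ is ergodic, almost every ergodic component of this limit projects to $\mathbb P$ as well.

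\underline{Step 4:} $T_\Omega$ has an ergodic measure of infinite entropy.

\underline{Proof:} Blocks start exactly when the orbit leaves $U$, and the family $\mathcal C$ is separated. So $z$ determines $\underline\Delta$. Thus $\mathcal X$ is identified with a Borel subset of $\mathbb A$, and $\widehat T$ is the first return map to this subset. By step 2,
$$\int\tau\,d\nu\le\sum_jp_jr_j+q<\infty.$$
Hence $\nu$ is induced by an ergodic $T_\Omega$-invariant probability $\mu$. Abramov's formula \cite{Ab} gives $h_\mu(T_\Omega)=h_\nu(\widehat T)/\int\tau\,d\nu$. This is infinite, because $(\widehat T,\nu)$ has the Bernoulli shift of step 2 as a factor.\qed

\medskip
\noindent\textbf{\underline{Proof of theorem \ref{generic}:}}
For $n\ge1$, let $\mathcal O_n\subset\mathcal F$ be the set of tables which have a frame and a finite separated family $\mathcal C$ of chains of a common length $r$, with $\log\#\mathcal C>n(r+q)$. It is open by the remark after definition \ref{chain}. By propositions \ref{many} and \ref{dense}, both $\mathcal O_n$ and $\mathcal F_+$ are dense. So $\mathcal F_+\cap\bigcap_n\mathcal O_n$ is residual. Its members have infinite entropy by corollary \ref{entropy}.\qed

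\medskip
\noindent\textbf{\underline{Proof of theorem \ref{finite}:}}
Let $\Omega$ and $\Lambda$ be as in proposition \ref{lipschitz}. By the variational principle, it suffices to show that $h_\mu(T_\Omega)\le2\log\Lambda$ for every ergodic $\mu$. Since $\partial\mathbb A$ consists of fixed points, we may assume that $\mu$ is carried by the interior.

Choose a compact subset of the interior with measure greater than $\frac12$. For fixed $\varepsilon>0$, it can be covered by $O(\Lambda^{2n})$ balls of radius $\varepsilon\Lambda^{-n}$ for the metric \eqref{metric}. This metric dominates a constant multiple of the flat metric on $(\R/L\Z)\times[0,L]$. So each of these balls lies in an $(n,C\varepsilon)$-Bowen ball for the flat metric.

By Katok's formula \cite[theorem 1.1]{K80}, $h_\mu(T_\Omega)$ is the limit, as the radius tends to $0$, of the exponential growth rate of the least number of Bowen balls which cover a set of measure at least $\frac12$. The bound follows.\qed

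\medskip
\noindent\textbf{\underline{Proof of theorem \ref{carleman}:}}
If \eqref{nqa} holds, use proposition \ref{example} and step 1 in the proof of theorem \ref{main}.

Suppose that \eqref{nqa} fails. By the Denjoy--Carleman theorem \cite[theorem 1.3.8]{Ho}, a function on an interval whose derivatives are bounded by $C^{k+1}k!M_k$, and which vanishes to infinite order at one point, is identically zero. Let $\Omega$ be a strictly convex table of class $C\{M\}$, defined by $\Phi$. At an infinitely flat point, the restriction of $\Phi$ to the tangent line would vanish to infinite order. Then $\partial\Omega$ would contain a segment. So there is no such point, and theorem \ref{finite} applies.\qed

\medskip
\noindent\textbf{\underline{Proof of theorem \ref{closure}:}}
By theorem \ref{finite}, each of (2) and (3) implies (1). Assume (1). After a rigid motion $\Omega\in\mathcal F$, so (2) follows from theorem \ref{generic}.

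For (3), take tables $\Omega_n\in\mathcal O_n$ which converge to $\Omega$. Convolving the function $u$ of $\Omega_n$ with the Poisson kernel gives real-analytic tables with $u''+u>0$, arbitrarily close to $\Omega_n$. If they are close enough, the frame and the chains of $\Omega_n$ persist. Their entropy then exceeds $n$ by corollary \ref{entropy}.\qed

\medskip
\noindent\textbf{\underline{Proof of theorem \ref{higher}:}}
Take $F$ and $b$ from proposition \ref{example}. Since $F$ is even and vanishes to infinite order at $0$, the function $F(|\xi|)+y^2$ is smooth for $\xi\in\R^{n-1}$ with $|\xi|<x(1)$. It is also strictly convex. So $\{F(|\xi|)+y^2\le b^2\}$ is a smooth strictly convex body of revolution. An orbit which starts in a meridian plane stays in it. Hence the planar example of proposition \ref{example} is a compact subsystem of the billiard map of this body.\qed

\end{document}
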